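# The number of everywhere unramified cusp forms over a function field and some applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus $g\ge2$ over $\mathbb F_q$. Let $G$ be $GL_{r+1}$, or a split simply connected almost simple group of rank $r$ in very good characteristic, with $r\geq 2$. We determine the dimension of the space of everywhere unramified cusp forms on $G$ up to a relative error $O(q^{-(g-1)r/10})$. The implied constant is absolute, so the field, the curve and the group may all vary.

We deduce an asymptotic formula for the number of irreducible $\ell$-adic local systems of growing rank on a fixed curve. We also show that every simple algebraic group is a geometric monodromy group on every projective curve of large genus over any finite field.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over $k=\mathbb F_q$, of characteristic $p$. Harder [Ha] proved that the everywhere unramified cusp forms on a split semisimple group over $k(X)$ form a finite-dimensional space. Drinfeld [Dr] counted them for $GL_2$, and Deligne [De2] proposed a general counting problem on this model. For $GL_n$, Yu [Yu1] showed that the count is a polynomial in the Weil numbers of $X$ with leading term $q^{(g-1)n^2+1}$.

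Much less is known for other groups. The problem is posed for split semisimple groups in [Yu3]. There the leading term as $q\to\infty$ is found under ramification conditions which exclude all Eisenstein series. No such condition is available in the unramified case. We know of no asymptotic formula in that case for a general group, even for fixed $G$ and $g$.

In this article we prove such a formula, uniformly in all parameters. Let $G$ be one of the following groups over $k$, with $r\ge2$:

- $GL_{r+1}$, in any characteristic;
- a split, simply connected, almost simple group of rank $r$ for which $p$ is very good.

Let $z\in\{0,1\}$ be the dimension of the center $Z_G$. Let $d_1,\dots,d_r\ge2$ be the degrees of the Weyl group, and let $h=|\mathrm{Pic}^0(X)|$. Put
$$m(G)=\Big(\frac h{q-1}\Big)^{z}q^{(g-1)\dim G^{der}}\prod_{i=1}^r\zeta_X(d_i),\qquad V=|Z_G(k)|\,m(G).$$
Fix a connected component of the stack of $G$-bundles on $X$, and let $S$ be the space of cusp forms on its $k$-points. When $G$ is semisimple, $S$ is the space of all everywhere unramified cusp forms.

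**Theorem 1.1.** *There is an absolute constant $C$ such that, for all $q$, $X$ and $G$ as above,*
$$|\dim S-V|\le C\,V\,q^{-(g-1)r/10}.$$

In particular $S\neq0$ for all but finitely many triples $(q,X,G)$. For fixed $g$ and fixed semisimple type, $\dim S\sim|Z_G(k)|\,q^{(g-1)\dim G}$ as $q\to\infty$.

We truncate by semistability. The integral of the automorphic kernel of the unit Hecke operator over the semistable locus is the number of isomorphism classes of semistable bundles. We expand it by semisimple conjugacy classes and estimate the unipotent terms in the Lie algebra.

Two difficulties arise. First, when $q$ is fixed, dimension counts do not control numbers of points. We need estimates that remain useful for $q=g=2$ and $r\to\infty$. Second, cuspidality consists of infinitely many linear conditions. We show that, for functions supported on semistable bundles, it suffices to impose them in a range of degrees polynomial in $g$ and $r$. No knowledge of the residual spectrum is required.

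**Remark 1.2.** The formula of [Yu1] is exact, but its leading term refers to fixed $g$ and $n$. Abe and Yu [AY] interpret the same count by a Lefschetz formula on a $p$-adic moduli space. Kubrak [Ku] studies masses of stacks of bundles as $g\to\infty$. Jakob and Yun [JY] express the number of absolutely indecomposable $G$-bundles through Higgs bundles when $q$ is large. To our knowledge, the uniformity in Theorem 1.1 is new also for $GL_n$. The theorem does not cover other isogeny types or bad characteristic, and we have not optimized the exponent $1/10$.

### 1.1. Some applications

Fix a prime $\ell\ne p$. Let $C_n(X)$ be the number of isomorphism classes of irreducible $\overline{\mathbb Q}_\ell$-local systems of rank $n$ on $X_{\bar k}$ fixed by Frobenius.

**Theorem 1.3.** *For $n\ge3$ we have, with an absolute implied constant,*
$$C_n(X)=h\,q^{(g-1)(n^2-1)}\,\zeta_X(2)\cdots\zeta_X(n)\,\big(1+O(q^{-(g-1)(n-1)/10})\big).$$

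A separate use of canonical reductions gives an existence theorem in every characteristic.

**Theorem 1.4.** *For each irreducible root system there is a constant $g_0$ with the following property. Let $X$ have genus $g\ge g_0$ over any finite field, and let $G$ be the split adjoint group of that type. Then $G$ has an everywhere unramified cuspidal Hecke eigenform whose Langlands parameter $\pi_1(X)\to\widehat G(\overline{\mathbb Q}_\ell)$ maps $\pi_1(X_{\bar k})$ to a Zariski dense subgroup.*

### 1.2. Structure of the article

Section 2 fixes notations. Section 3 treats nilpotent sections, and Section 4 compares the masses attached to subgroups of $G$. Section 5 splits Theorem 1.1 into two statements. The first is proved in Sections 6 and 7, the second in Section 8. Section 9 contains the applications.

## 2. Notations

### 2.1. Groups

Let $F=k(X)$, with adèles $\mathbb A$ and integral adèles $\mathcal O$. For an $F$-group $U$ we write $[U]=U(F)\backslash U(\mathbb A)$. Gothic letters denote Lie algebras.

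Fix a split maximal torus $T$ of $G$ and a Borel subgroup $B\supset T$. Fix a Weyl-invariant rational scalar product $(\ ,\ )$ on $X_*(T)_{\mathbb R}$, and transport it to all maximal tori.

A cocharacter $\lambda$ of a reductive group $H$ defines a grading $\mathfrak h=\bigoplus\mathfrak h_j$ and a parabolic subgroup $P(\lambda)=L(\lambda)U(\lambda)$ with Lie algebra $\mathfrak h_{\ge0}$.

Let $\mathcal C$ be the smallest set of $k$-subgroups of $G$ which contains $G$ and is stable under two operations:

- taking the connected centralizer of a semisimple $k$-point;
- taking a $k$-subgroup which becomes a Levi subgroup over $\bar k$.

Its members are connected reductive groups of maximal rank. For $H\in\mathcal C$ put
$$\Delta(H)=\tfrac12(\dim G-\dim H),\qquad w(H)=1+\Delta(H)/r,$$
$$b(H)=\dim Z_H-z+\#\{\text{simple factors of }H_{\bar k}\}.$$
For a standard Levi subgroup $L$ of $G$, let $c(L)$ be the number of simple roots outside $L$.

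### 2.2. Bundles

The *mass* of a groupoid is the sum of $1/|\mathrm{Aut}|$ over its isomorphism classes.

Put $\mathfrak a_H=X_*(Z_{H,\bar k})_{\mathbb R}$. The *slope* of an $H$-bundle $E$ is the element $\mu\in\mathfrak a_H$ with $\deg\chi(E)=\langle\chi,\mu\rangle$ for all characters $\chi$ of $H_{\bar k}$. The slope of a parabolic reduction is that of its Levi bundle. Extension of the structure group within $\mathcal C$ projects slopes orthogonally.

An $H$-bundle of slope $\mu$ is *semistable* if, over $\bar k$, the slope $\mu'$ of every reduction to every $P(\lambda)$ satisfies $(\lambda,\mu'-\mu)\le0$. We use two consequences.

**(S1)** If an $H$-bundle induces a semistable $H'$-bundle of slope $\mu$, where $H\subset H'$ are in $\mathcal C$, then it is semistable of slope $\mu$. To see this, apply the inequality to cocharacters of $H$, beginning with the central ones.

**(S2)** If a reduction of a semistable bundle to $P(\lambda)$ has $(\lambda,\mu'-\mu)\ge0$, then $\mu'=\mu$ and the Levi bundle is semistable. Indeed, modulo $\mathfrak a_H$, $\lambda$ is a combination with positive coefficients of the fundamental coweights attached to $P(\lambda)$. Each of these pairs non-positively with $\mu'-\mu$, hence pairs to zero. For semistability, use $N\lambda+\lambda'$, with $\lambda'$ a cocharacter of $L(\lambda)$ and $N\gg0$.

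By Behrend [Be], every bundle has a unique *canonical reduction*, which is defined over $k$. It is characterized by two properties: its Levi bundle is semistable, and its slope is positive on the simple roots outside the Levi subgroup.

Let $P=LU$ and let $E$ be an $L$-bundle. The $P$-bundles with Levi bundle $E$ are the torsors under $U_E$. This group scheme is filtered by vector groups whose sum is $\mathfrak u_E$. So these torsors have mass $q^{-\chi(\mathfrak u_E)}$, and they fall into at most $q^{h^1(\mathfrak u_E)}$ isomorphism classes.

### 2.3. Cusp forms

For a standard Levi subgroup $M$ of $G$, the set of $M$-bundles is $M(F)\backslash M(\mathbb A)/M(\mathcal O)$. The constant term $f_P(E)$ of a function $f$ is its mass-weighted average over the $U_E$-torsors.

Let $S(M,\mu)$ be the space of cuspidal functions on $M$-bundles of slope $\mu$. Let $\mathcal N(M,\mu)$ be the number of isomorphism classes of semistable $M$-bundles of slope $\mu$. The fixed component for $G$ corresponds to a slope $\mu_0$. Thus $S=S(G,\mu_0)$, and we put $\mathcal N=\mathcal N(G,\mu_0)$.

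### 2.4. Constants

Put $Q=q^{g-1}$. The letter $C$ denotes an absolute constant, and $\Lambda$ denotes a quantity $\exp(C\log^2(gr))$. Both may grow from line to line, finitely many times.

Only finitely many triples $(q,X,G)$ have $Q^r$ below a given bound, and for $GL_n$ the component matters only modulo $n$. We may therefore assume, until the end of Section 8, that $Q^r$ is so large that
$$\Lambda\le Q^{r/80}.\tag{2.1}$$

## 3. Nilpotent elements in good characteristic

The groups in $\mathcal C$ are *standard* in the sense of [McN, Proposition 4]. In particular $p$ is good for them, their adjoint orbits are separable, and their Lie algebras carry non-degenerate invariant forms.

**Proposition 3.1** (Premet, McNinch). *Let $H$ be an inner form, over a field $K\supset k$, of a group in $\mathcal C$. Let $e\in\mathfrak h(K)$ be nilpotent and non-zero. There is a $K$-cocharacter $\lambda$ of $H^{der}$, called associated with $e$, such that $e\in\mathfrak h_2$ and the following hold.*

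1. *The group $P(\lambda)$ is the instability parabolic of the line through $e$. The dominant conjugate of $\lambda$ depends only on the geometric orbit of $e$. It is a weighted Dynkin diagram, so it takes the values $0,1,2$ on simple roots.*
2. *The map $\mathrm{ad}(e):\mathfrak h_j\to\mathfrak h_{j+2}$ is injective for $j<0$ and surjective for $j\ge0$. In particular the $L(\lambda)$-orbit of $e$ is open in $\mathfrak h_2$.*
3. *Over $\overline K$ there is a homogeneous polynomial $f$ on $\mathfrak h_2$, of positive degree, with $f(e)\ne0$ and $f(lv)=\chi(l)f(v)$ for $l\in L(\lambda)$. Here $\chi$ is a positive multiple of $(\lambda,\cdot)$.*

*Proof.* For existence, rationality and (1), see [Pr, §2] and [McN, Theorems 21 and 26]. The centralizer of $e$ is smooth and lies in $P(\lambda)$. This gives injectivity in (2), and surjectivity follows by duality. Since $\lambda$ is optimal, (3) is the Kirwan–Ness criterion; see [Pr, §2] and [RR, §1]. ∎

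Let $E$ be an $H$-bundle and $A$ a line bundle. Let $e$ be a non-zero nilpotent section of $\mathfrak h_E\otimes A$. The proposition, applied at the generic point, gives a dominant cocharacter $\lambda$, called the *type* of $e$. It also gives a reduction of $E$ to $P(\lambda)$, determined by $e$, in which $e$ is a section of $\mathfrak h_{\ge2}$.

The leading term $v$ of $e$ lies generically in the open orbit of $\mathfrak h_2$. So $f(v)$ is a non-zero section of a line bundle. The slope $\mu'$ of the reduction therefore satisfies
$$\langle\chi,\mu'\rangle+\deg f\cdot\deg A\ge0.\tag{3.1}$$

The next lemma follows the method of Ramanan and Ramanathan [RR]. We work over $\bar k$. Let $L$ be a Levi subgroup of $H\in\mathcal C$, and let $Z$ be its maximal central torus. Let $\mathfrak h^\alpha$ be the weight space of a non-zero weight $\alpha$ of $Z$. Let $E$ be a semistable $L$-bundle of slope $\mu$.

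**Lemma 3.2.** *If $\langle\alpha,\mu\rangle+\deg A<0$, then $H^0(\mathfrak h^\alpha_E\otimes A)=0$.*

*Proof.* Trivialize $E$ and $A$ over $\bar k(X)$. A non-zero section $e$ is nilpotent, since $Z$ scales it non-trivially. For the same reason $Z$ normalizes the instability parabolic $P$ of $e$, so $Z\subset P$. Hence $P\cap L$ is a parabolic subgroup of $L$ over $\bar k(X)$. After changing the trivialization, $P=P(\lambda)$, where $\lambda$ is a constant cocharacter of $L$ which is $P$-conjugate to one associated with $e$.

Let $\mu'$ be the slope of the reduction of $E$ to $P\cap L$. Then (3.1) holds for $\mu'$, and semistability gives $\langle\chi,\mu'\rangle\le\langle\chi,\mu\rangle$. The leading term of $e$ lies in $\mathfrak h^\alpha$, and $f$ does not vanish on it. Thus $\chi|_Z=(\deg f)\alpha$. It follows that $\langle\alpha,\mu\rangle+\deg A\ge0$. ∎

**Corollary 3.3.** *Let $W=\mathfrak h^\alpha_E$ have rank $n$, and suppose $a=\langle\alpha,\mu\rangle\ge0$.*

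1. *We have $h^0(W)\le(\lfloor a\rfloor+1)n$ and $h^1(W)\le gn$. If $a>2g-2$, then $h^1(W)=0$.*
2. *Let $g=2$. If $a=0$, then $2h^0(W)\le n+h^0(W^*)$. If $a>0$, then $h^1(W)\le(3n-1)/2$.*

*Proof.* We have $\deg W=na$ and $W^*\cong\mathfrak h^{-\alpha}_E$. By the lemma, $W(-D)$ has no sections when $D$ is effective of degree $\lfloor a\rfloor+1$. This bounds $h^0(W)$, and Riemann–Roch bounds $h^1(W)$. The vanishing follows from Serre duality and the lemma.

Let $g=2$. If $a>1$, then $W^*\otimes\omega_X(-x)$ has no sections for any point $x$. So $h^1(W)\le n\le(3n-1)/2$.

If $a\le1$, the canonical pencil gives an exact sequence
$$0\to W\otimes\omega_X^{-1}\to W^{\oplus2}\to W\otimes\omega_X\to0.$$
Its first term has no sections. Hence
$$2h^0(W)\le h^0(W\otimes\omega_X)=n(a+1)+h^0(W^*).$$
For $a>0$ the last term vanishes. Then $h^1(W)\le(3n-na)/2$, and $na$ is a positive integer. ∎

## 4. Combinatorics of roots and comparison of masses

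**Lemma 4.1.** *Let $H\in\mathcal C$, and let $L$ be a standard Levi subgroup of $G$.*

1. *A proper closed symmetric subsystem of an irreducible root system of rank $r'$ omits at least $2r'$ roots. In particular $\Delta(H)\ge r$ if $H\ne G$.*
2. *$b(H)\le4w(H)$.*
3. *$\Delta(L)\ge c(L)(r+1)/2$.*
4. *If $L=L(\lambda)$ for the type $\lambda$ of a non-zero nilpotent element of $\mathfrak g$, then $\Delta(L)\ge4r/3$.*

*Proof.* (1) The span of the omitted roots is stable under all reflections, so it is the whole space.

(2) We have $b(G)=1$ and $b(H)\le r$. With (1), this settles the exceptional types. For classical types use the usual coordinates $e_1,\dots,e_n$, with $n\ge r$. Join $i$ and $j$ when some $\pm e_i\pm e_j$ is a root of $H$. Let the connected components have sizes $n_1,\dots,n_t$. Each contributes at most $2$ to $b(H)$, while
$$\Delta(H)\ge\sum_{i<j}n_in_j\ge(t-1)n/2.$$

(3) The sum of the simple roots along a path in the Dynkin diagram is a root. With $c=c(L)$, there are $cr-\binom c2\ge c(r+1)/2$ paths with an endpoint outside $L$.

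(4) Outside type $A$, a proper parabolic subgroup has codimension at least $2r-1$ in types $B_r$ and $C_r$, and at least $2r-2$ in type $D_r$ with $r\ge4$. The minima for $G_2,F_4,E_6,E_7,E_8$ are $5,15,16,27,57$. In type $A$ the weighted diagrams are symmetric, so $G/P(\lambda)$ is not a projective space. Its dimension is then $3$ if $r=2$, and at least $2r-2$ if $r\ge3$. ∎

By (1) and (2.1), we have $\Lambda^{w(H)}\le Q^{\Delta(H)/40}$ for $H\ne G$. Also $c(L)\le2w(L)$ and $\sum_{L\ne G}(2r)^{-c(L)}\le1$. Absorbing $(2r)^{c(L)}$ into $\Lambda^{w(L)}$, we obtain
$$\sum_{L\ne G}\Lambda^{w(L)}Q^{-\Delta(L)/8}\le Q^{-r/10},\tag{4.1}$$
where $L$ runs over the proper standard Levi subgroups.

Put $\theta=0$ if $g\le50$, and $\theta=4/5$ if $g>50$. Put $a_n=|X(\mathbb F_{q^n})|-q^n-1$.

**Lemma 4.2.** *The sum $\Sigma=\sum_{n\ge1}|a_n|/(nq^n)$ is at most $\theta\log Q+C$.*

*Proof.* The Weil bound gives $\Sigma\le-2g\log(1-q^{-1/2})$. This suffices if $g\le50$ or $q\ge5$.

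Fix $q\le4$. By [VD], for each $n$ we have $\limsup|X(\mathbb F_{q^n})|/g\le q^{n/2}-1$ as $g\to\infty$. Dominated convergence gives
$$\limsup_{g\to\infty}\frac\Sigma g\le\sum_n\frac{q^{n/2}-1}{nq^n}=\log(1+q^{-1/2})<\tfrac45\log q.\qquad∎$$

Let $m(H,\mu)$ be the mass of all $H$-bundles of slope $\mu$.

**Proposition 4.3.** *We have $m(G,\mu_0)=m(G)$. For $H\in\mathcal C$ and any $\mu$,*
$$m(H,\mu)\le(Cr)^{b(H)}\,m(G)\,Q^{-2\Delta(H)+\theta r}.$$

*Proof.* Write the zeta function of $X$ as $P_X(t)/((1-t)(1-qt))$. Let $(e_i,\epsilon_i)$ be the degrees and Frobenius eigenvalues of the fundamental invariants of the Weyl group of $H$, including those of degree $1$. The $\epsilon_i$ are roots of unity.

The Siegel mass formula says that each geometric component of $\mathrm{Bun}_H$ defined over $k$ has mass
$$Q^{\dim H}\prod_i\frac{P_X(\epsilon_iq^{-e_i})}{1-\epsilon_iq^{-e_i}}\ \prod_{e_i\ge2}\frac1{1-\epsilon_iq^{1-e_i}}.$$
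In this form it follows from the Atiyah–Bott description of the cohomology [HS] and the trace formula [BD]. For $H=G$ it equals $m(G)$. The number of components of a given slope is at most $|\pi_1(H^{der})|\le(r+1)^{b(H)}$.

Divide by $m(G)$. The factor coming from $Z_G$ cancels, and $\zeta_X(d_i)>1$. It remains to bound the other $r$ factors for $H$. In a simple group each degree occurs at most twice. So the denominators contribute at most $C^{b(H)}$, and
$$\sum_{i=1}^rq^{-ne_i}\le\min(r,2b(H))\,q^{-n}.$$
Since $\log P_X(t)=\sum a_nt^n/n$, the numerators contribute at most
$$\exp\big(\min(r,2b(H))\,\Sigma\big)\le C^{b(H)}Q^{\theta r}.\qquad∎$$

## 5. Statements of the main theorems

Theorem 1.1 follows at once from the next two statements, which hold under (2.1).

**Theorem 5.1.** *The number of semistable bundles satisfies $|\mathcal N-V|\le2VQ^{-r/10}$.*

**Theorem 5.2.** *The space of cusp forms satisfies $|\dim S-\mathcal N|\le VQ^{-r/10}$.*

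## 6. Nilpotent contributions and Jordan decomposition

For $H\in\mathcal C$, let $\nu(H,\mu)$ be the mass of pairs $(E,e)$, where $E$ is a semistable $H$-bundle of slope $\mu$ and $e$ is a nilpotent section of $\mathfrak h_E$. Let $\nu_\lambda(H,\mu)$ be the part where $e$ has type $\lambda$. We give $e=0$ the type $\lambda=0$.

For a given $\lambda$, write $P(\lambda)=LU$ and $n_j=\dim\mathfrak h_j$.

### 6.1. Integration over the unipotent radical

The following is a global form of the change of variables used for nilpotent orbital integrals in [Ra].

**Lemma 6.1.** *We have*
$$\nu_\lambda(H,\mu)\le Q^{n_1+n_2}\sum_E\frac{q^{h^0(\mathfrak h_{2,E})}}{|\mathrm{Aut}\,E|}\le Q^{n_1+n_2}q^{n_2}\,m(L,\mu).$$
*The sum is over the semistable $L$-bundles of slope $\mu$ for which $\mathfrak h_{2,E}$ has a section lying generically in the open orbit.*

*Proof.* We may assume $\lambda\neq0$. A pair of type $\lambda$ determines a reduction to $P(\lambda)$, which its automorphisms preserve. Since $(\lambda,\mu)=0$, (3.1) and (S2) show that the Levi bundle $E$ is semistable of slope $\mu$. In particular every $\mathfrak h_{j,E}$ has degree $0$.

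Fix $E$ and the leading term $v$, and twist $U$ and the $\mathfrak h_j$ by $E$. Give $[U]$ and all $[\mathfrak h_j]$ volume $1$. The mass of $U_E$-torsors equipped with a lift of $v$ to $\mathfrak h_{\geq2}$ is
$$\frac1{\mathrm{vol}\,U(\mathcal O)}\int_{[U]}\sum_{y\in\mathfrak h_{\ge3}(F)}\mathbf 1\big(\mathrm{Ad}(u^{-1})(v+y)\big)\,du,\tag{6.1}$$
where $\mathbf 1$ is the characteristic function of the integral points.

For $j\ge2$ put
$$\Phi_j(u)=\sum_{y\in(\mathfrak h_3\oplus\dots\oplus\mathfrak h_j)(F)}\ \int_{\mathfrak h_{>j}(\mathbb A)}\mathbf 1\big(\mathrm{Ad}(u^{-1})(v+y+y')\big)\,dy'.$$
For large $j$ this is the integrand of (6.1).

Let $j\ge3$, and let $U_{j-2}\subset U$ be the normal subgroup with Lie algebra $\mathfrak h_{\ge j-2}$. An element of $U_{j-2}$ with image $x\in\mathfrak h_{j-2}$ acts on $v+\mathfrak h_{\ge3}$, modulo $\mathfrak h_{>j}$, as translation by $[x,v]$. By Proposition 3.1(2), the map $x\mapsto[x,v]$ is a surjection of compact groups $[\mathfrak h_{j-2}]\to[\mathfrak h_j]$. Averaging over $[U_{j-2}]$ therefore turns $\Phi_j$ into $\Phi_{j-1}$.

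So the integral of $\Phi_j$ over $[U]$ is independent of $j$. The function $\Phi_2$ is constant, equal to $\mathrm{vol}\,\mathfrak h_{\ge3}(\mathcal O)$. Thus (6.1) equals
$$q^{\chi(\mathfrak h_{\ge3,E})-\chi(\mathfrak u_E)}=Q^{n_1+n_2}.$$
Summing over $v$ and $E$ gives the first inequality. The second follows from Corollary 3.3(1). ∎

**Proposition 6.2.** *For $H\in\mathcal C$ we have $\nu(H,\mu)\le\Lambda^{w(H)}m(G)\,Q^{-2\Delta(H)+\theta r}$.*

*Proof.* Call a simple root of $H_{\bar k}$ marked if $\lambda$ is non-zero on it. Let $j_i$ be the number of marked roots in the $i$-th simple factor. Then $b(L)\le b(H)+3\sum j_i$.

A Dynkin diagram has at most one branch node. So at most $j_i$ pairs of marked nodes have no marked node between them. The path joining any other pair gives a root of weight at least $3$. Hence
$$\dim\mathfrak h_{\ge3}\ge\sum_ij_i(j_i-3)/2.$$

We have $\Delta(L)=\Delta(H)+n_1+n_2+\dim\mathfrak h_{\ge3}$ and $2\le q\le Q$. Lemma 6.1 and Proposition 4.3 then give
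$$\nu_\lambda(H,\mu)\le(Cr)^{b(H)}m(G)\,Q^{-2\Delta(H)+\theta r}\prod_i(Cr)^{3j_i}2^{-j_i(j_i-3)}.$$
There are at most $\prod(2r)^{j_i}$ types with given $(j_i)$, and
$$\sum_{j\ge0}(Cr)^{4j}2^{-j(j-3)}\le\exp(C\log^2r).$$
We conclude by Lemma 4.1(2). ∎

By (2.1) it follows that, for $H\subset L$ in $\mathcal C$,
$$\nu(H,\mu)\le\Lambda^{w(L)}m(G)\,Q^{-2\Delta(L)+\theta r}\,Q^{-(\Delta(H)-\Delta(L))}.\tag{6.2}$$

### 6.2. Expansion by semisimple classes

We sort automorphisms by their semisimple parts and move the unipotent parts to the Lie algebra, as is done for truncated traces in [Yu2, Yu3].

Let $L$ be a standard Levi subgroup of $G$, and put $\mathfrak l'=\mathfrak l\cap\mathrm{Lie}(G^{der})$.

**Lemma 6.3.** *We have*
$$\mathcal N(L,\mu)\le\sum_s\nu(L_s,\mu),\tag{6.3}$$
*where $s$ runs over the semisimple classes of $L(k)$. Moreover, summing over semistable $L$-bundles of slope $\mu$,*
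$$\sum_E\frac{q^{h^0(\mathfrak l'_E)}}{|\mathrm{Aut}\,E|}\le q^r\Lambda^{w(L)}m(G)\,Q^{-2\Delta(L)+\theta r}.\tag{6.4}$$

*Proof.* The number $\mathcal N(L,\mu)$ is the mass of pairs $(E,\gamma)$, with $E$ semistable of slope $\mu$ and $\gamma\in\mathrm{Aut}\,E$. Write $\gamma=\gamma_s\gamma_u$, with commuting factors of order prime to $p$ and of $p$-power order respectively.

The map $X\to L/\!/L$ defined by $\gamma_s$ is constant. So $\gamma_s$ lies everywhere in a single semisimple class. This class has a $k$-point $s$ by Lang's theorem. It is isomorphic to $L/L_s$, and $L_s$ is connected because $L^{der}$ is simply connected [SS].

Thus $(E,\gamma_s)$ is the same as an $L_s$-bundle. By (S1), this bundle is semistable of slope $\mu$. A $G$-equivariant Springer isomorphism over $k$ (see [SS, III.3]) restricts to one for $L_s$, by taking fixed points. It turns $\gamma_u$ into a nilpotent section. This proves (6.3).

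For (6.4), use the Jordan decomposition in the finite-dimensional restricted Lie algebra $H^0(\mathfrak l_E)$ over $k$. The centralizer in $L$ of a semisimple element of $\mathfrak l$ is connected, and is geometrically a Levi subgroup [St2]. The same argument bounds the left side by $\sum_s\nu(L_s,\mu)$, where $s$ now runs over the Frobenius-stable semisimple orbits in $\mathfrak l'$.

These orbits correspond to the Frobenius-stable orbits of the Weyl group of $L$ in the $r$-dimensional space $\mathfrak t\cap\mathfrak l'$. There are $q^r$ of them. Now apply (6.2). ∎

## 7. Proof of Theorem 5.1

For $G$ itself, Proposition 6.2 can be improved.

**Proposition 7.1.** *We have $\nu(G,\mu_0)\le m(G)(1+Q^{-r/10})$.*

*Proof.* The type $\lambda=0$ contributes at most $m(G)$. Each proper standard Levi subgroup $L$ occurs for at most $2^{c(L)}$ types. By (4.1) it suffices to prove, with $\Delta=\Delta(L)$, that
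$$\nu_\lambda(G,\mu_0)\le\Lambda^{w(L)}m(G)\,Q^{-\Delta/8}.$$

If $g\ge3$, Lemma 6.1 and Proposition 4.3 give the bound $\Lambda^{w(L)}m(G)\,Q^{-\Delta+\theta r}q^\Delta$. This suffices, since $r\le\Delta$ and $\theta+1/(g-1)\le7/8$.

Let $g=2$, so that $Q=q$ and $\theta=0$. Let $E$ occur in the sum of Lemma 6.1, with generic section $v$. Then $\mathrm{ad}(v)$ embeds the sheaf $\mathfrak g_{-2,E}\cong\mathfrak g_{2,E}^*$ in $\mathfrak l'_E$. By Corollary 3.3(2),
$$2h^0(\mathfrak g_{2,E})\le n_2+h^0(\mathfrak l'_E).$$
The Cauchy–Schwarz inequality, Proposition 4.3 and (6.4) now give
$$\nu_\lambda(G,\mu_0)\le q^{n_1+3n_2/2}\cdot q^{r/2}\Lambda^{w(L)}m(G)\,q^{-2\Delta}\le\Lambda^{w(L)}m(G)\,q^{(r-\Delta)/2}.$$
By Lemma 4.1(4), $(r-\Delta)/2\le-\Delta/8$. ∎

We next count semisimple classes. Let $L$ be a standard Levi subgroup, and write $L^{der}=\prod L_i$, with $L_i$ almost simple of rank $r_i$.

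A semisimple class of $L(k)$ is determined by its image in the split torus $(L/L^{der})(k)$ and by the values in $k$ of the fundamental characters [St1, §6]. For each possible image, fix a lift $t\in Z_L(\bar k)$ and write $s=t\prod s_i$. The values of the characters belonging to $L_i$ depend only on $t$ and $s_i$. If $s_i$ is central in $L_i$, there are at most $r_i+1$ possibilities for them.

Hence the number of classes for which $s_i$ is non-central exactly when $i\in I$ is at most
$$(q-1)^{z+c(L)}(r+1)^{b(L)}\prod_{i\in I}q^{r_i}.\tag{7.1}$$
For these classes, Lemma 4.1(1) gives $\Delta(L_s)-\Delta(L)\ge\sum_{i\in I}r_i$. Inserting (6.2) and (7.1) into (6.3), we obtain the following bound, which is used in Section 8.

**Proposition 7.2.** *For every standard Levi subgroup $L$ and every $\mu$,*
$$\mathcal N(L,\mu)\le\Lambda^{w(L)}\,V\,q^{c(L)}\,Q^{-2\Delta(L)+\theta r}.$$

*Proof of Theorem 5.1.* Apply (6.3) to $G$. By Proposition 7.1, the central classes contribute at most $V(1+Q^{-r/10})$.

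There are at most $(q-1)^zq^r$ other classes, and each has $\Delta(G_s)\ge r$. By Proposition 6.2 they contribute at most
$$V\max_{\Delta\ge r}Q^{\,r+\Delta/40-2\Delta+4r/5}\le VQ^{-r/10}.$$
This proves the upper bound.

An unstable $G$-bundle has a reduction to a maximal standard parabolic subgroup $LU$ with $\deg\mathfrak u_E=n\ge1$. The integer $n$ determines the slope of the reduction. By §2.2, Proposition 4.3 and (4.1), the unstable bundles have mass at most
$$\sum_{L\ \mathrm{maximal}}\Lambda^{w(L)}m(G)\,Q^{-\Delta(L)+\theta r}\sum_{n\ge1}q^{-n}\le m(G)\,Q^{-r/10}.$$
Every automorphism group contains $Z_G(k)$. Hence $\mathcal N\ge V(1-Q^{-r/10})$. ∎

## 8. Proof of Theorem 5.2

### 8.1. Reduction theory and the upper bound

Let $L\subset M$ be standard Levi subgroups. We say that an $M$-bundle has *type* $(L,\mu')$ if its canonical reduction has Levi subgroup $L$ and slope $\mu'$. The next lemma is an explicit form of Harder's theorem on the support of cusp forms.

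**Lemma 8.1.** *A cuspidal function on $M$-bundles vanishes on bundles of type $(L,\mu')$, unless $0<\langle\beta,\mu'\rangle\le2g-2$ for every simple root $\beta$ of $M$ outside $L$.*

*Proof.* Suppose $\langle\beta,\mu'\rangle>2g-2$. Let $M'U'$ be the maximal standard parabolic subgroup of $M$ attached to $\beta$. The canonical reduction induces a reduction to $M'U'$, with Levi bundle $E'$.

The bundle $\mathfrak u'_{E'}$ is filtered by bundles $\mathfrak g^\alpha_{E_L}$, where $E_L$ is the canonical Levi bundle and $\langle\alpha,\mu'\rangle>2g-2$. By Corollary 3.3(1), it has no $H^1$. So all $U'_{E'}$-torsors are isomorphic. The value of the function at our bundle is therefore its constant term at $E'$, which is zero. ∎

**Lemma 8.2.** *If $L\ne G$, there are at most $\Lambda^{w(L)}VQ^{-\Delta(L)/6}$ isomorphism classes of $M$-bundles of type $(L,\mu')$.*

*Proof.* Put $\Delta=\Delta(L)$ and $c=c(L)$. Then $c\le2\Delta/3$ by Lemma 4.1(3).

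Proposition 7.2 bounds the number of Levi bundles. Each one gives at most $q^\eta$ classes. Here $\eta$ is the sum of the $h^1(\mathfrak g^\alpha_{E_L})$ over the positive weights $\alpha$ occurring in $\mathfrak m$. All these weights have $\langle\alpha,\mu'\rangle>0$.

If $g\ge3$, then $\eta\le g\Delta$, and
$$q^{c+\eta}Q^{-2\Delta+\theta r}\le Q^{\Delta\left(-1+\theta+\frac5{3(g-1)}\right)}\le Q^{-\Delta/6}.$$

If $g=2$, Corollary 3.3(2) bounds $\eta$ by the sum of $(3\dim\mathfrak g^\alpha-1)/2$ over all positive weights in $\mathfrak g$. There are at least $c$ such weights, so $\eta\le(3\Delta-c)/2$. Hence
$$c+\eta-2\Delta\le(c-\Delta)/2\le-\Delta/6.\qquad∎$$

Fix the slope $\mu$ of the $M$-bundle. The difference $\mu'-\mu$ is the combination of the fundamental coweights of $M$ with coefficients $\langle\beta,\mu'\rangle$. The entries of inverse Cartan matrices are at most $Cr$. Also, $\mu'$ is determined by $\mu$ and $c(L)$ integers, namely the degrees attached to the fundamental weights outside $L$.

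So Lemma 8.1 leaves at most $(Cgr^2)^{c(L)}$ values of $\mu'$. We obtain
$$\dim S(M,\mu)\le\sum_{L\subset M}\Lambda^{w(L)}VQ^{-\Delta(L)/6}\qquad(M\ne G).\tag{8.1}$$
For $M=G$, the same count and (4.1) give
$$\dim S\le\mathcal N+VQ^{-r/10}.$$

### 8.2. A finite test for cuspidality

We use the following standard criterion. A function $f$ on $G$-bundles is cuspidal if $f_P$ is orthogonal to all $S(M,\mu)$, for all proper standard $P=MU$. Indeed, a non-zero constant term along a minimal such $P$ would itself be cuspidal.

**Proposition 8.3.** *Let $f$ be supported on the semistable $G$-bundles of slope $\mu_0$. Let $P=MU$ be a proper standard parabolic subgroup, let $2\rho_P=\det\mathfrak u$, and put $R=12g\,\Delta(M)^2$. Suppose that $f_P$ is orthogonal to $S(M,\mu)$ whenever $\langle2\rho_P,\mu\rangle\ge-R$. Then $f_P$ is orthogonal to every $S(M,\mu)$.*

*Proof.* Each $S(M,\mu)$ is spanned by restrictions of cuspidal Hecke eigenforms $\varphi$ with central character of finite order. To see this, extend its elements periodically under a central lattice and diagonalize the Hecke operators. Fix such a $\varphi$.

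For $\xi\in\mathfrak a_{M,\mathbb C}^*$ vanishing on $\mathfrak a_G$, let $\mathrm{Eis}_P(\varphi,\xi)$ be the Eisenstein series. We use its meromorphic continuation, constant terms and functional equation [MW, II.1.7 and IV.1]. Let $\Psi_P(\xi)$ be its bilinear pairing with $f$, which is a finite sum. In the domain of convergence, unfolding gives
$$\Psi_P(\xi)=\sum_\mu a(\mu)\,q^{\langle\xi,\mu\rangle},$$
where $a(\mu)$ is a positive multiple of the pairing of $f_P$ and $\varphi$ in slope $\mu$.

Restrict to a line $\xi=\xi_0+2s\rho_P$ with $\xi_0$ generic, and put $t=q^{-s}$. By semistability, only slopes with $\langle2\rho_P,\mu\rangle\le0$ occur. So $\Psi_P$ is a power series in $t$ near $t=0$. By hypothesis, it vanishes there to order greater than $R$. For the opposite parabolic subgroup $P^-$, semistability shows in the same way that $\Psi_{P^-}$ is a power series in $t^{-1}$ near $t=\infty$.

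Let $P'$ be a parabolic subgroup with Levi subgroup $M$. By the Gindikin–Karpelevich formula, the intertwining operator from $P$ to $P'$ multiplies $\varphi$ by a constant times a product of some of the factors
$$\kappa_\beta=\frac{L(\langle\xi,\beta\rangle,\varphi,r_\beta)}{L(1+\langle\xi,\beta\rangle,\varphi,r_\beta)}.$$
Here $\beta$ runs over the weights of the central torus of $\widehat M$ in $\widehat{\mathfrak u}$, and $r_\beta$ is the corresponding representation of $\widehat M$. Each factor occurs at most once, and all of them occur for $P'=P^-$.

By V. Lafforgue [VL], $L(s,\varphi,r_\beta)$ is the $L$-function of a lisse sheaf of rank $\dim r_\beta$ on $X$. It is therefore a ratio of polynomials in $q^{-s}$ of degree at most $2g\dim r_\beta$. The number $\langle2\rho_P,\beta\rangle$ is a positive integer, at most $3\Delta(M)$. Also $\sum\dim r_\beta=\Delta(M)$.

We can thus write $\kappa_\beta=A_\beta(t)/D_\beta(t)$ with polynomials such that $A=\prod A_\beta$ has degree at most $R$. Put $D=\prod D_\beta$.

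The function $D(t)\,\mathrm{Eis}_P(\varphi,\xi)$ has no pole in $\mathbb C^\times$. Indeed, the cuspidal components of all its constant terms have no pole. By the criterion above, the leading coefficient at a pole would be a cusp form. It would also be orthogonal to all cusp forms, hence zero.

So $D\Psi_P$ is an entire function of $t$. By the functional equation, it is a constant multiple of $A\Psi_{P^-}$, which is $O(|t|^R)$ at infinity. It is therefore a polynomial of degree at most $R$. As it vanishes at $0$ to order greater than $R$, it is zero. Varying $\xi_0$ shows that every $a(\mu)$ vanishes. ∎

### 8.3. The lower bound

The functions on semistable $G$-bundles of slope $\mu_0$ form a space of dimension $\mathcal N$. Impose on it the conditions of Proposition 8.3, for every $P$. The resulting subspace lies in $S$.

By semistability, only those $\mu$ matter which project to $\mu_0$ and satisfy $\langle\varpi,\mu\rangle\le0$ for the fundamental weights $\varpi$ outside $M$. Here the $\varpi$ are taken to vanish on $\mathfrak a_G$. The character $2\rho_P$ is a combination of them with positive integer coefficients. So each $\langle\varpi,\mu\rangle$ lies in $[-R,0]$, and in a fixed coset of $\mathbb Z$.

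This leaves at most $(R+1)^{c(M)}\le(Cgr^4)^{c(M)}$ slopes. Each $L$ is contained in $2^{c(L)}$ standard Levi subgroups. By (8.1) and (4.1), the number of conditions is at most
$$\sum_{L\ne G}\Lambda^{w(L)}VQ^{-\Delta(L)/6}\le VQ^{-r/10}.$$
Hence $\dim S\ge\mathcal N-VQ^{-r/10}$. This proves Theorem 5.2, and with it Theorem 1.1. ∎

## 9. Some applications: counting and existence of local systems

We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

### 9.1. Proof of Theorem 1.3

Let $G=GL_n$, and take for $S$ the cusp forms on bundles of degree $1$. By Theorem 1.1, it suffices to show that $\dim S=C_n(X)$.

Consider the cusp forms on bundles of all degrees which are invariant under tensoring by a fixed line bundle of degree $1$. By multiplicity one, they have a basis of eigenforms $\varphi_\pi$. An $n$-th root of unity $\epsilon$ acts on them by multiplication by $\epsilon^{\deg E}$, and permutes the lines $\mathbb C\varphi_\pi$. The space $S$ is the isotypic part for the identity character $\epsilon\mapsto\epsilon$.

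A free orbit of lines contributes $1$ to $\dim S$. The first Whittaker coefficient of $\varphi_\pi$ is non-zero, and it involves only bundles of degree $n(n-1)(g-1)$. This degree is divisible by $n$, so the stabilizer of a line acts trivially on it. Hence a non-free orbit contributes $0$.

By the Langlands correspondence [LL], the free orbits correspond to the Frobenius-fixed irreducible local systems on $X_{\bar k}$; see [Yu1, §2]. ∎

### 9.2. Proof of Theorem 1.4

Now $G$ is split, simple and adjoint, and $p$ is arbitrary. Constants may depend on the root system.

**Poincaré series.** Let $U$ be the unipotent radical of $B$. Let $\psi$ be a non-trivial character of $\mathbb A/F$, and let $\psi_U$ be the corresponding generic character of $[U]$. Choose $t_0\in T(\mathbb A)$ such that, for every simple root $\alpha$, $\alpha(t_0)\mathcal O$ is the largest fractional ideal on which $\psi$ is trivial.

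Let $\lambda=(\lambda_v)$ be a finitely supported family of dominant coweights. Let $W_\lambda$ be the $(U(\mathbb A),\psi_U)$-equivariant, right $G(\mathcal O)$-invariant function supported on $U(\mathbb A)t_0\varpi^\lambda G(\mathcal O)$, with value $1$ at $t_0\varpi^\lambda$. Here $\varpi^\lambda=(\lambda_v(\varpi_v))_v$ for uniformizers $\varpi_v$. Put
$$\Pi_\lambda(x)=\sum_{\gamma\in U(F)\backslash G(F)}W_\lambda(\gamma x).$$

This function has finite support. The bundles in its support admit a $B$-reduction of slope
$$(2g-2)\rho^\vee-\sum_v\deg(v)\lambda_v.$$
If this slope is strictly dominant, the reduction is the canonical one. Its uniqueness has two consequences. First, $\Pi_0(t_0)=|T(k)|\ne0$. Second, $\Pi_\lambda$ and $\Pi_0$ have disjoint supports for every such $\lambda\ne0$.

By the Casselman–Shalika formula in the form of [FGKV], the Hecke operator attached to the irreducible representations of $\widehat G$ of highest weights $(\lambda_v)$ sends $\Pi_0$ to a multiple of $\Pi_\lambda$, up to duality of the weights.

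Let $\mathbf P$ be the spectral probability measure of $\Pi_0/\|\Pi_0\|$ for the Hecke operators on $L^2$. It is a measure on families $(x_v)$ of Satake parameters. Let $Y,Y'$ range over a fixed finite set of representations of $\widehat G$. We have shown that there is a constant $\delta>0$ such that
$$\int\mathrm{tr}(x_v|Y)\,\mathrm{tr}(x_{v'}|Y')\,d\mathbf P=\dim Y^{\widehat G}\cdot\dim Y'^{\widehat G}\tag{9.1}$$
for distinct places $v,v'$ of degree at most $\delta g$.

**A test representation.** There is a self-dual representation $Y$ with $Y^{\widehat G}=0$, and with $Y^H\ne0$ for every proper reductive subgroup $H$, connected or not.

Indeed, the proper closed subgroups of a compact semisimple group form a compact set for the Hausdorff metric. By [MZ], subgroups close to a given one are conjugate into it. So finitely many proper subgroups contain all others up to conjugacy. Each of them fixes a non-zero vector in some non-trivial irreducible representation. We take the sum of these representations and their duals.

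Put $N=\dim Y$ and $u=\lceil8\log_qg\rceil+u_0$, where $u_0$ is a large constant. Choose $g_0$ such that $u+N\le\delta g$ for $g\ge g_0$. By the Weil bound there is a place $v_0$ of degree $u$.

On the spectrum, complex conjugation of a trace corresponds to dualizing the representation. So (9.1) bounds the second moments of the $\mathrm{tr}(x_{v_0}|\wedge^iY)$ by a constant. It bounds the second moment of $\sum_{\deg v=n}\mathrm{tr}(x_v|Y)$ by $O(q^n)$.

By Chebyshev's inequality and Cauchy's bound for the roots of a polynomial, the following hold with probability $1-O(q^{-u/4})>0$:

- (a) the eigenvalues of $x_{v_0}$ on $Y$ have modulus at most $q^{u/8}$;
- (b) $\big|\sum_{\deg v=n}\mathrm{tr}(x_v|Y)\big|\le q^{3n/4}$ for $u<n\le u+N$.

**Monodromy.** By the spectral decomposition [MW, VI] and by [VL], almost every family $(x_v)$ consists of the Frobenius classes of a semisimple homomorphism $\sigma$ from the Weil group of $X$ to $\widehat G(\overline{\mathbb Q}_\ell)$. Either $\sigma$ is the parameter of a cusp form, or it can be taken to have values in a proper Levi subgroup. It therefore suffices to show that (a) and (b) force the geometric monodromy group $H$ of $\sigma$ to be $\widehat G$.

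By [LL], the constituents of the sheaf $\mathcal Y=Y\circ\sigma$ are pure. By (a), their weights are at most $1/4$. By [De1], the Frobenius eigenvalues on $H^i(X_{\bar k},\mathcal Y)$ then have modulus at most $q^{i/2+1/8}$.

Let $u<n\le u+N$, so that $g\le q^{n/8}$. Consider the trace formula for $\mathcal Y$ over $\mathbb F_{q^n}$.

- The points of degree $n$ contribute $O(nq^{3n/4})$, by (b).
- There are $O(gq^{n/2})$ other points, and they contribute $O(q^{3n/4})$.
- The groups $H^0$ and $H^1$ contribute $O(gq^{5n/8})=O(q^{3n/4})$.

So the Frobenius eigenvalues $z_j$ on $H^2(X_{\bar k},\mathcal Y)(1)\cong Y^H$ satisfy
$$\sum_jz_j^n=O(nq^{-n/4})\qquad(u<n\le u+N).$$

Suppose $H\ne\widehat G$. Then $Y^H$ is non-zero and self-dual, so $\max|z_j|\ge1$. Turán's second main theorem [Mo, Chapter 5] gives
$$\max_{u<n\le u+N}\Big|\sum_jz_j^n\Big|\ge\big(8e(u+N)\big)^{-N}.$$
This contradicts the previous estimate once $u_0$ is large. Hence $H=\widehat G$. ∎

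## References

- [AY] T. Abe, H. Yu, *A Lefschetz fixed-point formula for moduli of isocrystals*, arXiv:2612.37293.
- [Be] K. Behrend, *Semi-stability of reductive group schemes over curves*, Math. Ann. 301 (1995).
- [BD] K. Behrend, A. Dhillon, *Connected components of moduli stacks of torsors via Tamagawa numbers*, Canad. J. Math. 61 (2009).
- [De1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- [De2] P. Deligne, *Comptage de faisceaux $l$-adiques*, Astérisque 369 (2015).
- [Dr] V. Drinfeld, *Number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field*, Funct. Anal. Appl. 15 (1981).
- [FGKV] E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, *Geometric realization of Whittaker functions and the Langlands conjecture*, J. Amer. Math. Soc. 11 (1998).
- [Ha] G. Harder, *Chevalley groups over function fields and automorphic forms*, Ann. of Math. 100 (1974).
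- [HS] J. Heinloth, A. Schmitt, *The cohomology rings of moduli stacks of principal bundles over curves*, Doc. Math. 15 (2010).
- [JY] K. Jakob, Z. Yun, *Counting absolutely indecomposable $G$-bundles*, arXiv:2412.19116.
- [Ku] D. Kubrak, *On some asymptotic formulas for curves in positive characteristic*, arXiv:1412.0908.
- [LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).
- [VL] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).
- [McN] G. McNinch, *Nilpotent orbits over ground fields of good characteristic*, Math. Ann. 329 (2004).
- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press, 1995.
- [Mo] H. L. Montgomery, *Ten lectures on the interface between analytic number theory and harmonic analysis*, CBMS 84, 1994.
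- [MZ] D. Montgomery, L. Zippin, *A theorem on Lie groups*, Bull. Amer. Math. Soc. 48 (1942).
- [Pr] A. Premet, *Nilpotent orbits in good characteristic and the Kempf–Rousseau theory*, J. Algebra 260 (2003).
- [RR] S. Ramanan, A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984).
- [Ra] R. Ranga Rao, *Orbital integrals in reductive groups*, Ann. of Math. 96 (1972).
- [SS] T. Springer, R. Steinberg, *Conjugacy classes*, in Lecture Notes in Math. 131, 1970.
- [St1] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).
- [St2] R. Steinberg, *Torsion in reductive groups*, Adv. Math. 15 (1975).
- [VD] S. Vlăduţ, V. Drinfeld, *Number of points of an algebraic curve*, Funct. Anal. Appl. 17 (1983).
- [Yu1] H. Yu, *Comptage des systèmes locaux $\ell$-adiques sur une courbe*, Ann. of Math. 197 (2023).
- [Yu2] H. Yu, *A coarse geometric expansion of a variant of Arthur's truncated traces and some applications*, Pacific J. Math. 321 (2022).
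- [Yu3] H. Yu, *Number of cuspidal automorphic representations and Hitchin's moduli spaces*, arXiv:2110.13858.
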